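\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Q{{\mathbb Q}_p}
\def\Z{{\mathbb Z}_p}
\def\OO{\mathcal O}
\def\PP{\mathcal P}
\def\MM{\mathcal M}
\def\GL{\mathrm{GL}}
\def\an{\mathrm{an}}
\def\cont{\mathrm{cont}}
\def\val{\mathrm{val}}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fl{\mathfrak l}
\def\fn{\mathfrak n}
\def\fq{\mathfrak q}
\def\fc{\mathfrak c}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ext}{Ext}

\title{Locally analytic vectors and unitary principal series beyond $\GL_2(\Q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

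\begin{document}
\maketitle

\begin{abstract}
By work of Liu, Colmez and Liu--Xie--Zhang, the locally analytic vectors of the Banach representation of $\GL_2(\Q)$ attached to a trianguline Galois representation are built from principal series. We classify the admissible Banach representations with this property for reductive groups over any $p$-adic field $F\neq\Q$, under mild conditions on the group. They are exactly those built from continuous parabolic inductions of finite dimensional representations. It follows that every non-ordinary classical Hecke eigenspace for $\GL_n(F)$ in the completed cohomology of a definite unitary group has locally analytic subquotients which do not come from principal series. For $\GL_n(\Q)$ with $n\geq3$, we show that a description by the principal series of a generic crystabelian parameter forces its slopes and weights to split into blocks of size at most two.
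\end{abstract}

\tableofcontents

\section*{Introduction}

Let $p$ be an odd prime. For a $2$-dimensional irreducible crystabelian representation $V$ of $G_{\Q}$, Berger and Breuil \cite{BB} showed that the associated locally algebraic representation of $\GL_2(\Q)$ has an admissible unitary completion $\mathrm B(V)$, provided Frobenius is semi-simple. Liu \cite{Liu} then proved Breuil's conjecture that
\[
\mathrm B(V)_{\an}\cong A(\alpha)\oplus_{\pi(\beta)}A(\beta),
\]
an amalgam of two locally analytic principal series. Colmez \cite{Co} and Liu--Xie--Zhang \cite{LXZ} gave similar descriptions for all irreducible trianguline $V$. These $\mathrm B(V)$ are called \emph{unitary principal series}, although none of them is a subquotient of a continuous parabolic induction. We ask whether other groups have such representations.

\subsection*{Principal series in the $p$-adic Langlands program}

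Let $F$ be a finite extension of $\Q$. Much of what is known about the locally analytic vectors of Hecke eigenspaces for $\GL_n(F)$ concerns subrepresentations assembled from constituents of principal series; see \cite{Br}, \cite{BHS}, \cite{BH}, \cite{BD}. These are not expected to be the whole space, and the missing constituents are usually called supersingular.

The closest result that we know of is due to Y.~Ding \cite[\S4]{Di}. For $\GL_2$ over a quadratic extension, and under some hypotheses, he isolates a subquotient of a crystalline eigenspace having no principal series constituent as a subrepresentation. The theorems of Schraen and Wu that supersingular mod $p$ representations of $\GL_2(F)$ are not finitely presented for $F\neq\Q$ point in the same direction. We show that the existence of further constituents is a purely local fact, valid in every rank.

\subsection*{Banach representations built from principal series}

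Let $G$ be the group of $F$-points of a connected reductive group over $F$. A locally analytic representation of $G$ is called \emph{standard} if it has the form $(\Ind_P^G\sigma\otimes\pi)^{\an}$. Here $P$ is a parabolic subgroup, $\sigma$ is a finite dimensional continuous representation of $P$, and $\pi$ is a smooth representation of finite length of the Levi quotient. We allow $P=G$. So all principal series and all irreducible locally algebraic representations are standard.

Admissible representations have a (Gelfand--Kirillov) dimension, recalled in subsection 1.1. An admissible locally analytic representation of dimension $m>0$ is called \emph{non-principal} if none of its subquotients of dimension $m$ is a subquotient of a standard representation. In order to quote the theory of Orlik and Strauch, we use the following condition, which holds for $\GL_n$.
\begin{enumerate}
\item[$(*)$] The derived group is simply connected, and $p\geq5$ if it has a factor of type $G_2$.
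\end{enumerate}

\begin{theorem}[Theorem \ref{dichotomy}]\label{A}
Suppose that $F\neq\Q$ and that $(*)$ holds. For any admissible Banach representation $\Pi$ of $G$, exactly one of the following is true.
\begin{enumerate}
\item[(1)] $\Pi$ has a finite filtration whose graded pieces are quotients of representations $(\Ind_P^G\sigma)^{\cont}$ with $\sigma$ finite dimensional.
\item[(2)] $\Pi_{\an}$ has a non-principal subquotient.
\end{enumerate}
If $\Pi$ is irreducible, the subquotient in (2) can be chosen of the same dimension as $\Pi$.
\end{theorem}

We do not assume that $\Pi$ is unitary, has finite length, or has an infinitesimal character. For split $G$ with Borel subgroup $B$, call an absolutely irreducible locally algebraic representation \emph{ordinary} if, after extending scalars, it is a constituent of $(\Ind_B^G\delta)^{\an}$ for a unitary character $\delta$.

\begin{corollary}[Corollaries \ref{unitary} and \ref{global}]\label{B}
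Suppose moreover that $G$ is split. If an admissible unitary representation $\Pi$ contains a non-ordinary absolutely irreducible locally algebraic representation, then $\Pi_{\an}$ has a non-principal subquotient. This applies to every classical Hecke eigenspace for $\GL_n(F)$ on a definite unitary group whose local Galois representation is not triangular.
\end{corollary}

Thus for $F\neq\Q$ no amalgam of principal series constituents, however large, is the space of locally analytic vectors of a non-ordinary admissible unitary completion. If $G=\GL_2(F)$ and $\Pi_{\an}$ has an infinitesimal character, then $\Pi_{\an}$ has finite length by P.~Ding \cite{PD}. In that case we obtain an irreducible supersingular constituent.

Theorem \ref{A} is false for $F=\Q$, by Liu's theorem. For $\GL_n(\Q)$ we prove a substitute in the crystabelian setting. Let $h_1,\dots,h_n$ be integers, and let $\phi_1,\dots,\phi_n$ be smooth characters of $\Q^\times$ with $\phi_i\phi_j^{-1}\neq|x|$ for all $i,j$. For $v,w\in S_n$ put
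\[
\mathrm{PS}(v,w)=\Big(\Ind_B^{\GL_n(\Q)}\ \bigotimes_{i=1}^n x^{h_{v(i)}}\phi_{w(i)}(x|x|)^{1-i}\Big)^{\an}.
\]
For $n=2$, $h=(0,k-1)$ and $\phi=(\alpha,\beta)$, these include $A(\alpha)$ and $A(\beta)$.

\begin{theorem}[Corollary \ref{crys}]\label{C}
Let $n\geq3$, and let $\Pi\neq0$ be an admissible unitary representation of $\GL_n(\Q)$. Suppose that $\Pi_{\an}$ has finite length and that each of its constituents occurs in some $\mathrm{PS}(v,w)$. Then for some $v,w$, the numbers $h_{v(i)}+\val(\phi_{w(i)}(p))$ can be divided into pairs and singletons, each of sum zero.
\end{theorem}

This is the numerical pattern of a representation induced from copies of $\GL_2(\Q)$ and $\Q^\times$. For $n=3$ it fails as soon as no $\val(\phi_i(p))$ is an integer. We do not obtain a full classification over $\Q$, and we do not construct the non-principal subquotients explicitly.

The proof of Theorem \ref{A} has three steps. Suppose that the largest subquotients of $\Pi_{\an}$ come from standard representations. First, the growth of multiplicities along congruence subgroups shows that the characteristic variety of $\Pi$ is a union of annihilators of rational parabolic subalgebras. Second, for $F\neq\Q$ this union is disconnected in codimension one, so the reflexive hull of $\Pi^*$ splits over a small open subgroup. Third, as the subgroup varies, these splittings turn the hull into a sheaf on a union of flag varieties, that is, into a sum of induced representations. For Theorem \ref{C} we compute the Euler characteristic of a derived Jacquet module in two ways.

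Several ingredients are borrowed. The comparison of an Iwasawa module with its distribution modules goes back to Ardakov and Wadsley \cite{AW}; Sorgdrager \cite{So} and P.~Ding \cite{PD} use it to bound dimensions and lengths. The second step is an analogue of Hartshorne's connectedness theorem \cite{Ha} and of extension theorems for microdifferential modules (see \cite{KV}). Section 4 combines the geometric lemma of Bernstein and Zelevinsky, a cancellation familiar from the Atiyah--Bott formula, and Emerton's slope inequality \cite[Lemma 4.4.2]{Em}.

\section*{Notation and conventions}

The coefficient field $L$ is a finite extension of $\Q$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $k$. We normalize $\val(p)=1$. We put $d=[F:\Q]$ and fix a uniformizer $\pi_F$ of $F$. All Lie groups, their dimensions and their locally analytic vectors are taken over $\Q$. Lie algebras are denoted by gothic letters. Subrepresentations are closed.

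For a compact open subgroup $K$ of $G$, put $\Lambda(K)=\OO[[K]]$ and let $D(K)$ be the algebra of $L$-valued locally analytic distributions. We use the following results of \cite{ST02} and \cite{ST03} without comment. Duality identifies admissible Banach representations of $K$ with finitely generated $\Lambda(K)[1/p]$-modules, and admissible locally analytic representations with coadmissible $D(K)$-modules. The functor $\Pi\mapsto\Pi_{\an}$ is exact, and $(\Pi_{\an})^*=D(K)\otimes_{\Lambda(K)}\Pi^*$. A \emph{lattice} in $\Pi^*$ is a finitely generated $\Lambda(K)$-submodule which spans it.

Induction is unnormalized, and $G$ acts by right translation. We identify $P\backslash G$ with the set of conjugates of $P$ by $Pg\mapsto g^{-1}Pg$.

\section{Characteristic cycles of locally analytic representations}

In this section $F$ is arbitrary. We show that a subquotient of maximal dimension of $\Pi_{\an}$ which comes from a standard representation has a linear characteristic variety.

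\subsection{Characteristic cycles}

Call an $\OO_F$-lattice $\fl\subset\fg$ \emph{small} if $[\fl,\fl]\subset p\fl$ and the exponential maps $\fl$ onto an open uniform subgroup $K=K(\fl)$ of $G$. Every lattice becomes small after multiplication by a power of $p$. Put $S=\mathrm{Sym}_k(k\otimes_{\Z}\fl)$. For an $F$-subspace $\fq\subset\fg$, let $Z_\fq\subset\mathrm{Spec}\,S$ be the zero locus of $\fq\cap\fl$. It is a linear subspace defined over $\mathbb F_p$, of dimension $\dim_{\Q}\fg/\fq$.

Choose a $\Z$-basis $(x_i)$ of $\fl$ and put $b_i=\exp(x_i)-1$. A \emph{radius} is a number $r=p^{-1/p^j}$ with $j\geq1$. It defines the norm $\|\sum c_\alpha b^\alpha\|_r=\sup|c_\alpha|r^{|\alpha|}$ on $D(K)$, with completion $D_r(K)$. We filter $k[[K]]$ by the powers of its maximal ideal, and $\Lambda(K)$ and $D_r(K)$ by this norm. By \cite[\S4]{ST03},
\[
\gr k[[K]]=S,\qquad \gr_r\Lambda(K)=S[\epsilon],\qquad \gr_rD_r(K)=S[\epsilon^{\pm1}],
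\]
where $\epsilon$ is the symbol of $\varpi$. For $x\in\fl$, the element $\exp(x)-1$ represents the image of $x$ in $S$. Finitely generated modules are given good filtrations. The support of the graded module, and its multiplicities along the components of the support, do not depend on the filtration.

Let $V$ be an admissible locally analytic representation, and put $V^*_r=D_r(K)\otimes_{D(K)}V^*$. This is exact in $V$. Set
\[
\dim V=\dim G-\min\{i:\Ext^i_{D(K)}(V^*,D(K))\neq0\},
\]
which does not depend on $K$. By \cite[\S8]{ST03}, the support of $\gr V_r^*$ has dimension at most $\dim V+1$, with equality for $r$ close to $1$.

Given $m\geq\dim V$, let $\mathcal Z_r(V)$ be the $(m+1)$-dimensional cycle of $\gr V_r^*$ on $\mathrm{Spec}\,S\times\mathbb G_m$, and let $e_r(V)$ be the sum of its coefficients. Both are additive in exact sequences. For $r$ close to $1$, we have $e_r(V)>0$ if and only if $\dim V=m$.

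Let $\Pi$ be an admissible Banach representation and $M\subset\Pi^*$ a lattice. We write $\Ch(\Pi)$ for the support of $\gr(M/\varpi M)$, and $\dim\Pi$ for its dimension. We write $\mathcal Z(\Pi)$ for the cycle of $\gr(M/\varpi M)$ in that dimension, and $e(\Pi,K)$ for the sum of its coefficients. Note that $\dim\Pi\leq0$ if and only if $\Pi$ is finite dimensional over $L$.

\begin{lemma}\label{compare}
For $r$ close to $1$ and suitable good filtrations,
\[
\gr_rM\cong\gr(M/\varpi M)[\epsilon],\qquad \gr(\Pi_{\an})_r^*\cong\gr(M/\varpi M)[\epsilon^{\pm1}].
\]
In particular $\dim\Pi_{\an}=\dim\Pi$ and $\mathcal Z_r(\Pi_{\an})=\mathcal Z(\Pi)\times\mathbb G_m$.
\end{lemma}

\begin{proof}
Choose the first three terms $\bar F_2\to\bar F_1\to\bar F_0$ of a filtered free resolution of $M/\varpi M$ whose graded complex is exact. As $M$ is $\OO$-flat, they lift to the first three terms $F_2\to F_1\to F_0$ of a free resolution of $M$. We give the lifted bases the same degree shifts.

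Let $\sum c_\alpha b^\alpha$ be a matrix entry, and let $s$ be the degree prescribed for it by the shifts. Then $c_\alpha\in\varpi\OO$ for $|\alpha|<s$. If $|\varpi|<r^s$, the entry has norm at most $r^s$, and its symbol in that degree is the reduction of $\sum_{|\alpha|=s}c_\alpha x^\alpha$. There are finitely many entries. So for $r$ close to $1$, the graded complex of $F_\bullet$ is $(\gr\bar F_\bullet)[\epsilon]$, and that of $D_r(K)\otimes F_\bullet$ is $(\gr\bar F_\bullet)[\epsilon^{\pm1}]$.

These complexes are exact in the middle. Hence the last map is strict in both cases, and its cokernel commutes with $\gr$.
\end{proof}

\begin{lemma}\label{scale}
Put $K_n=K(p^n\fl)$ and $m=\dim\Pi$. Then $e(\Pi,K_n)=p^{nm}e(\Pi,K)$. If $\Ch(\Pi)$ is a union of subspaces $Z_\fq$ for $K$, then it is the corresponding union for $K_n$.
\end{lemma}

\begin{proof}
In $k[[K]]$ we have $\exp(p^nx_i)-1=b_i^{p^n}$. So the filtration induced on $k[[K_n]]$ is its adic filtration rescaled, with graded ring $k[x_i^{p^n}]\subset S$. A good filtration over $k[[K]]$ is therefore good over $k[[K_n]]$, and the cycle is pushed forward by the $p^n$-th power Frobenius. This map has degree $p^{nm}$ on each $m$-dimensional variety, and it preserves subspaces defined over $\mathbb F_p$.
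\end{proof}

\subsection{Orlik--Strauch representations}

Let $I=(\Ind_P^G\sigma\otimes\pi)^{\an}$ be standard, and put $\PP=P\backslash G$. The ring $C^\infty(\PP)$ of locally constant functions acts on $I$ by multiplication.

\begin{definition}
A representation $V$ is \emph{elementary over $\PP$} if $V\cong V_1/V_2$, where $V_2\subset V_1$ are subrepresentations of such an $I$ which are stable under $C^\infty(\PP)$. For $U\subset\PP$ open and closed, we put $V(U)=1_U\cdot V$.
\end{definition}

The representations $\mathcal F_P^G(M,\pi)$ of Orlik and Strauch, with $\pi$ of finite length, are cut out of standard representations by differential equations. So they are elementary. The next statement is proved in \cite{OS} for split groups and algebraic weights. In general it follows from the exactness, induction and irreducibility properties of $\mathcal F_P^G$ in \cite[\S1.6, \S2 and the appendix]{AH}.

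\begin{proposition}\label{OS}
Assume $(*)$. After a finite extension of $L$, a standard representation has finite length and its constituents have the form $\mathcal F_Q^G(M,\pi')$. In particular they are elementary.
\end{proposition}

\begin{lemma}\label{local}
Let $V\neq0$ be elementary over $\PP$. Let $K=K(\fl)$, and let $U$ be the $K$-orbit of $Q\in\PP$.
\begin{enumerate}
\item[(i)] The $K$-representation $V(U)$ has the same dimension as $V$.
\item[(ii)] For $r$ close to $1$, the support of $\gr V(U)^*_r$ lies in $Z_\fq\times\mathbb G_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $U'$ be the $K$-orbit of $gQg^{-1}$. Choose an open normal subgroup $K'\subset K$ with $gK'g^{-1}\subset K$, and let $U_1$ be the $K'$-orbit of $Q$. Then $V(U)$ is a direct sum of $K$-translates of $V(U_1)$, while $gV(U_1)$ is a direct summand of $V(U')$. Hence $\dim V(U)\leq\dim V(U')$. So all orbits give the same dimension, and $V$ is the direct sum of the $V(U)$.

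(ii) We may assume $V=I$. The restriction of $\pi$ to a compact open subgroup is a direct sum of finite dimensional representations. Evaluating functions at a point above $Q$, we get finite dimensional $(K\cap Q)$-stable subspaces of $I(U)^*$ whose $K$-translates span a dense subspace. As $I(U)^*_r$ is noetherian, it is generated by the images $E_1,\dots,E_l$ of finitely many of them. We filter it using bases of the $E_i$.

Let $x$ run through a $\Z$-basis of $\fq\cap\fl$, and put $b=\exp(x)-1$. The eigenvalues of $b$ on $E_i$ have the form $\mu\zeta-1$. Here $\zeta$ is a $p$-power root of unity, and $\mu$ lies in a finite set depending only on $\sigma$ and $x$, with $|\mu-1|<1$. Take $r>|\mu-1|$ for all such $\mu$. Since $p$ is odd, no $|\zeta-1|$ is a radius. So no eigenvalue has absolute value $r$.

The operator $b$ has norm at most $r$. Hence all its eigenvalues on $E_i$ have absolute value less than $r$. Thus $\|b^jv\|<r^j$ for $v\in E_i$ and large $j$, and $x$ is nilpotent on the graded module.
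\end{proof}

An elementary representation can have dimension much smaller than $\dim\PP$. The next proposition rules this out for the largest subquotients of a Banach representation.

\begin{proposition}\label{growth}
Let $\Pi$ be an admissible Banach representation of dimension $m$. Let $V$ be a subquotient of $\Pi_{\an}$ of dimension $m$ which is elementary over $\PP$. Then $\dim\PP=m$. Moreover, in the notation of Lemma \ref{local}, $\mathcal Z_r(V(U))$ is a positive multiple of $Z_\fq\times\mathbb G_m$ for $r$ close to $1$.
\end{proposition}

\begin{proof}
Lemma \ref{local} gives $m\leq\dim\PP$. The group $K_n$ has at least $Cp^{n\dim\PP}$ orbits on $\PP$, with $C>0$ independent of $n$. Compute cycles with respect to $K_n$, at a radius close to $1$. By Lemma \ref{local}(i), each orbit contributes at least $1$ to $e_r(V)$. So Lemmas \ref{compare} and \ref{scale} give
\[
Cp^{n\dim\PP}\leq e_r(V)\leq e_r(\Pi_{\an})=e(\Pi,K_n)=p^{nm}e(\Pi,K).
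\]
Letting $n$ grow, we get $\dim\PP\leq m$. The last assertion follows from Lemma \ref{local}, since $Z_\fq$ is irreducible of dimension $m$.
\end{proof}

\section{Reflexive Iwasawa modules}

In this section $A=\Lambda(K)$ for $K=K(\fl)$, filtered by the norm of some radius. We rescale the filtration so that it is indexed by integers. For a finitely generated $A$-module $N$, we write $\Ch(N)$ for the support of $\gr N$ in $Y=\mathrm{Spec}\,\gr A$. Its codimension is the grade of $N$.

\subsection{Reflexive hulls}

Fix an integer $c$ and put $E(N)=\Ext^c_A(N,A)$. For $N$ of grade at least $c$, the \emph{hull} of $N$ is $N^\flat=E(E(N))$. Call $N$ \emph{pure} if all its nonzero submodules have grade $c$, and \emph{reflexive} if $N=N^\flat$. The ring $A$ is Auslander regular, and we use the following facts from \cite{Bj} and \cite[Chapter III]{LVO}.
\begin{enumerate}
\item[(a)] $N^\flat$ is pure. The natural map $N\to N^\flat$ has kernel of grade at least $c+1$ and cokernel of grade at least $c+2$.
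\item[(b)] A map whose kernel and cokernel satisfy these bounds induces an isomorphism of hulls. In particular $N^\flat$ is reflexive.
\item[(c)] A pure module has a good filtration for which all associated primes of $\gr N$ have height $c$.
\end{enumerate}
The functor $E$ commutes with restriction to open subgroups, and so does the hull. If $N$ is $\OO$-flat, then so are $E(N)$ and $N^\flat$, because $E(N/\varpi N)=0$.

\subsection{A decomposition theorem}

\begin{proposition}\label{hartogs}
Let $N$ be reflexive. Suppose that $\Ch(N)=Z_1\cup Z_2$, where each $Z_i$ is a union of irreducible components and $Z_1\cap Z_2$ has codimension at least $c+2$ in $Y$. Then $N=N_1\oplus N_2$ with $\Ch(N_i)=Z_i$.
\end{proposition}

\begin{proof}
Filter $N$ as in (c). Let $\tilde A=\bigoplus_{i\in\mathbb Z}(\mathrm{Fil}^iA)h^{-i}$ be the Rees ring and $\tilde N$ the Rees module. Thus $\tilde A/h=\gr A$ and $\tilde A/(h-1)=A$.

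In $A_n=\tilde A/h^n$, the element $p$ is nilpotent. So is $\mathrm{ad}(f)$ for every $f$, since $\gr A$ is commutative. The formula
\[
f^{p^j}g=\sum_i\binom{p^j}{i}\mathrm{ad}(f)^i(g)\,f^{p^j-i}
\]
then shows that $f^{p^j}$ is central for large $j$. We may therefore localize $A_n$-modules at any element of $\gr A$, by inverting a central lift of one of its powers. In this way $\tilde N/h^n$ defines a sheaf $\mathcal N_n$ of $A_n$-modules on $Y$, supported on $Z_1\cup Z_2$. There are exact sequences
\begin{equation}\label{seq}
0\longrightarrow\mathcal N_n\stackrel{h}\longrightarrow\mathcal N_{n+1}\longrightarrow\mathcal N_1\longrightarrow0.
\end{equation}

Put $W=Y\setminus(Z_1\cap Z_2)$ and $H_n=\Gamma(W,\mathcal N_n)$. The module $H_n$ is graded, since $W$ is covered by finitely many principal open sets with homogeneous equations. The sets $Z_i\cap W$ are disjoint and closed in $W$. Hence $H_n=H_{n,1}\oplus H_{n,2}$ according to supports, compatibly with $n$.

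Every associated point of $\gr N$ lies in $W$, and its closure meets $Y\setminus W$ in codimension at least $2$. By Grothendieck's finiteness theorem \cite[5.11.1]{EGA}, $H_1$ is a finitely generated $\gr A$-module.

Let $H$ be the inverse limit of the $H_n$, taken degree by degree. By (\ref{seq}), $h$ is injective on $H$ and $H/hH$ embeds in $H_1$. So $H/hH$ is finitely generated. In each degree $H$ is $h$-adically separated and $\tilde A$ is $h$-adically complete. Hence $H$ is finitely generated.

Therefore $N'=H/(h-1)H$ is a finitely generated $A$-module with a good filtration, and
\[
\gr N\subset\gr N'\subset H_1.
\]
It follows that $N\subset N'$ and $\Ch(N'/N)\subset Z_1\cap Z_2$. By (b), $N=N'^\flat$. Finally $N'=N_1'\oplus N_2'$ with $\Ch(N_i')\subset Z_i$, and we take $N_i=N_i'^\flat$.
\end{proof}

\section{Determination of the principal series for $F\neq\Q$}

We assume $d\geq2$ throughout this section. The following theorem does not need $(*)$.

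\begin{theorem}\label{main}
Let $\Pi$ be an admissible Banach representation of $G$ of dimension $m>0$. Suppose that $\Pi_{\an}$ has a finite filtration in which each graded piece is elementary or has dimension less than $m$. Then there are parabolic subgroups $P_1,\dots,P_l$ with $\dim P_j\backslash G=m$, finite dimensional continuous representations $\sigma_j$ of $P_j$, and a morphism
\[
\bigoplus_{j=1}^l(\Ind_{P_j}^G\sigma_j)^{\cont}\longrightarrow\Pi
\]
whose kernel has dimension at most $m-2$ and whose cokernel has dimension at most $m-1$.
\end{theorem}

\subsection{Construction of idempotents}

Fix a group $K_0=K(\fl_0)$ and put $c=\dim G-m$. Let $M$ be the hull of a $\Lambda(K_0)$-lattice in $\Pi^*$. An element $g\in G$ gives a semilinear isomorphism between the restrictions of $\Pi^*$ to $K_0\cap g^{-1}K_0g$ and to $gK_0g^{-1}\cap K_0$. It extends to $M[1/p]$ by functoriality, and the extension is unique by (a).

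So $M[1/p]$ is the dual of an admissible Banach representation $\Pi^\flat$ of $G$. By (a), the natural map $\Pi^\flat\to\Pi$ has kernel and cokernel as in the theorem. We have to show that $\Pi^\flat$ is a sum of induced representations.

Let $V_i$ be the graded pieces of dimension $m$ in the given filtration. Each $V_i$ is elementary over some $\PP_i$, and $\dim\PP_i=m$ by Proposition \ref{growth}. Let $\PP$ be the union of the $\PP_i$ inside the set of all parabolic subgroups. It is a profinite set with finitely many $G$-orbits, and $C^\infty(\PP)$ acts on every $V_i$.

For an open subgroup $K\subset K_0$, let $\mathcal A_K$ be the quotient of the category of coadmissible $D(K)$-modules of dimension at most $m$ by those of smaller dimension. In $\mathcal A_K$ the object $\MM=(\Pi^\flat_{\an})^*$ is isomorphic to $(\Pi_{\an})^*$. So it has a filtration with graded pieces $V_i^*$. This is compatible with shrinking $K$ and with the action of $G$.

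Let $\mathcal E$ be the ring of endomorphisms of $M[1/p]$ which are $\Lambda(K)$-linear for some $K$. By purity and Lemma \ref{compare}, a nonzero element of $\mathcal E$ induces a nonzero endomorphism of $\MM$ in $\mathcal A_K$.

\begin{definition}
Let $U\subset\PP$ be open and closed. A \emph{projector for $U$} is a central idempotent $e_U\in\mathcal E$ which, in $\mathcal A_K$ for small $K$, preserves the filtration of $\MM$ and induces $1_U$ on each $V_i^*$.
\end{definition}

If $e$ and $e'$ are projectors for $U$, then $e(1-e')$ and $e'(1-e)$ are nilpotent idempotents. Hence $e=e'$. The sets which have a projector therefore form a $G$-stable Boolean algebra, and
\begin{equation}\label{boole}
e_{U\cap U'}=e_Ue_{U'},\qquad e_{\PP\setminus U}=1-e_U,\qquad e_{gUg^{-1}}=g\,e_U\,g^{-1}.
\end{equation}

\begin{proposition}\label{projector}
Every open and closed subset of $\PP$ has a projector, and this projector preserves $M$.
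\end{proposition}

\begin{proof}
For an $\OO_F$-lattice $\fl\subset\fg$, consider the map sending $Q\in\PP$ to the image of $\fq\cap\fl$ in $\fl/\pi_F\fl$. Its fibres are open and closed. As $\fl$ varies they separate the points of $\PP$: given $Q\neq Q'$, let $\fl$ be spanned by a basis of $\fg$ adapted to both $\fq$ and $\fq'$. By compactness these fibres generate the Boolean algebra of all open and closed subsets. So it is enough to treat one fibre $U$. Let $U'$ be its complement.

After scaling, $\fl$ is small and $K=K(\fl)\subset K_0$. The group $K$ acts trivially on $\fl/p\fl$, so it preserves $U$. Put
\[
Z=\bigcup_{Q\in U}Z_\fq,\qquad Z'=\bigcup_{Q\in U'}Z_\fq.
\]
These are finite unions of $m$-dimensional linear spaces. By (c) and Lemma \ref{compare}, $\Ch(\Pi^\flat)$ is equidimensional. So Proposition \ref{growth} and the additivity of cycles give $\Ch(\Pi^\flat)=Z\cup Z'$.

Let $Q\in U$ and $Q'\in U'$. The images of $\fq\cap\fl$ and $\fq'\cap\fl$ in $\fl/\pi_F\fl$ are distinct and have the same dimension. So some $x\in\fq\cap\fl$ is primitive in the free $\OO_F$-module $\fl/(\fq'\cap\fl)$. Then $\OO_Fx$ is a direct summand of this module, of rank $d$ over $\Z$. Hence
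\begin{equation}\label{codim}
\dim(Z_\fq\cap Z_{\fq'})\leq m-d\leq m-2.
\end{equation}
This is the only place where $F\neq\Q$ is used.

For a radius close to $1$ we have $\Ch(M)=(Z\cup Z')\times\mathbb A^1$. Proposition \ref{hartogs} now gives a decomposition $M=M_1\oplus M_2$ of $\Lambda(K)$-modules, with $M_1$ belonging to $Z$ and $M_2$ to $Z'$. Let $e$ be the projection onto $M_1$.

By Lemma \ref{scale} and (\ref{codim}), a $\Lambda(K_n)$-linear map between $M_1$ and $M_2$, in either direction, has image of grade greater than $c$. By purity it is zero. Hence $e$ is central in $\mathcal E$.

Consider the objects of $\mathcal A_K$ whose cycle is supported on $Z\times\mathbb G_m$ for all $r$ close to $1$. They form a Serre subcategory, and so do those belonging to $Z'$. The two subcategories have no nonzero object in common. They contain $e\MM$ and $(1-e)\MM$ respectively. It follows that $e$ preserves every subobject of $\MM$. It also follows that $e$ induces on every subquotient its unique decomposition into two objects of these subcategories.

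By Proposition \ref{growth}, $V_i^*=V_i(U)^*\oplus V_i(U')^*$ is such a decomposition. So $e$ is a projector for $U$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Transposing the projectors, we obtain an action of $C^\infty(\PP)$ on $\Pi^\flat$ satisfying (\ref{boole}). Give $\Pi^\flat$ the norm whose unit ball $\Theta$ is dual to $M$. All the $e_U$ preserve $\Theta$. The projectors of the $G$-orbits commute with $G$, so we may pass to a direct summand and assume $\PP=P\backslash G$.

Let $\sigma$ be the separated completion of $\Pi^\flat$ for the seminorm $\inf_{U\ni P}\|e_Uv\|$. By (\ref{boole}), it is a Banach representation of $P$. If $\sigma^0$ is its unit ball, then $\sigma^0/\varpi$ is the stalk at $P$ of the $C^\infty(\PP,k)$-module $\Theta/\varpi$. Define
\[
\Phi:\Pi^\flat\longrightarrow(\Ind_P^G\sigma)^{\cont},\qquad \Phi(v)(g)=\text{the class of }gv.
\]
This map is continuous, $G$-equivariant and $C^\infty(\PP)$-linear.

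Let $U_0$ be the $K_0$-orbit of $P$. Then $\Phi$ sends $e_{U_0}\Theta$ to $(\Ind_{K_0\cap P}^{K_0}\sigma^0)^{\cont}$. Modulo $\varpi$, this is a map of $C^\infty(U_0,k)$-modules which is bijective on the stalk at $P$. By equivariance it is bijective on all stalks, hence bijective. Both lattices are $\varpi$-adically complete and $\OO$-flat, so $\Phi$ is an isomorphism over $U_0$. Finitely many $G$-translates of $U_0$ cover $\PP$. Hence $\Phi$ is an isomorphism.

It remains to bound $\sigma$. The group $K_0\cap P$ is pro-$p$. So a subrepresentation of $\sigma^0/\varpi$ of dimension $s$ over $k$ has $s$ trivial constituents. The dual of $\Ind_{K_0\cap P}^{K_0}k$ has dimension $\dim\PP=m$. Hence $s\leq e(\Pi^\flat,K_0)$. As $\sigma^0/\varpi$ is smooth, it is finite dimensional, and so is $\sigma$. \qed

\subsection{Non-principal subquotients}

\begin{theorem}\label{dichotomy}
Theorem \ref{A} is true.
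\end{theorem}

\begin{proof}
Suppose (1) holds. Then every subquotient of $\Pi_{\an}$ has a finite filtration by subquotients of standard representations, and one graded piece has its full dimension. So (2) fails.

Now let $m=\dim\Pi>0$, and suppose that $\Pi_{\an}$ has no non-principal subquotient of dimension $m$. By Lemma \ref{compare}, a filtration of $\Pi_{\an}$ has at most $e(\Pi,K)$ graded pieces of dimension $m$. Choose a finite filtration with as many such pieces as possible.

Each such piece $V$ has subrepresentations $V_2\subset V_1$ for which $V_1/V_2$ has dimension $m$ and is a subquotient of a standard representation. By maximality, $V_2$ and $V/V_1$ have smaller dimension. By Proposition \ref{OS}, Theorem \ref{main} applies to $\Pi\otimes_LL'$ for some finite extension $L'$. Restricting scalars and projecting to $\Pi$, we get a morphism
\[
\bigoplus_j(\Ind_{P_j}^G\sigma_j)^{\cont}\longrightarrow\Pi
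\]
with the $\sigma_j$ finite dimensional, whose cokernel has dimension less than $m$.

If $\Pi$ is irreducible, this morphism is surjective, which proves the last assertion. In general, if (2) fails for $\Pi$ then it fails for the cokernel, and (1) follows by induction on $m$. The induction starts with finite dimensional $\Pi$, for which we take $P=G$.
\end{proof}

\subsection{Unitary representations}

In this subsection $G$ is split and satisfies $(*)$. Let $T\subset B$ be a split maximal torus and a Borel subgroup.

\begin{lemma}\label{slope}
Let $P\supset B$, and let $\sigma$ be an absolutely irreducible finite dimensional continuous representation of $P$. Suppose that there is a nonzero morphism $\varphi$ from $(\Ind_P^G\sigma)^{\cont}$ to a unitary representation. Then, after a finite extension of $L$, $(\Ind_P^G\sigma)^{\cont}$ embeds in $(\Ind_B^G\delta)^{\cont}$ for a unitary character $\delta$ of $T$.
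\end{lemma}

\begin{proof}
Every unipotent element of $B$ has $T$-conjugates tending to $1$, so it acts unipotently on $\sigma$. By Kolchin's theorem, the unipotent radical of $P$ acts trivially. For the same reason, after enlarging $L$, the representation $\sigma|_B$ has a one-dimensional quotient. This quotient gives an embedding into a principal series. It remains to show that the character $\delta$ of any $T$-eigenvector $v\in\sigma$ is unitary.

Let $\bar N$ be the unipotent radical opposite to that of $P$. For a compact open subgroup $\Omega\subset\bar N$, let $f_\Omega$ be the function supported on $P\Omega$ with value $v$ on $\Omega$. Then $tf_\Omega=\delta(t)f_{t\Omega t^{-1}}$ for $t\in T$. Since $\sigma$ is irreducible, the $G$-translates of the $f_\Omega$ span a dense subspace. So $\varphi(f_\Omega)\neq0$ for some $\Omega$.

If the sets $t^j\Omega t^{-j}$ for $j\geq0$ stay in a compact set, then
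\[
\|\varphi(f_\Omega)\|=\|\varphi(t^jf_\Omega)\|\leq C|\delta(t)|^j,
\]
and so $|\delta(t)|\geq1$.

Let $z\in T$ strictly contract $\bar N$. For large $j$, $f_\Omega$ is a sum of $\bar N$-translates of $\delta(z)^{-j}z^jf_\Omega$. Hence $|\delta(z)|\leq1$, and so $|\delta(z)|=1$. For any $t\in T$, the first inequality applies to $tz^j$ with $j$ large. Thus $|\delta(t)|\geq1$ for all $t$, and $\delta$ is unitary.
\end{proof}

\begin{corollary}\label{unitary}
Let $\Pi$ be an admissible unitary representation of $G$ such that $\Pi_{\an}$ has no non-principal subquotient. After a finite extension of $L$, $\Pi$ has a finite filtration by subquotients of representations $(\Ind_B^G\delta)^{\cont}$ with $\delta$ unitary. In particular, every absolutely irreducible locally algebraic subquotient of $\Pi_{\an}$ is ordinary.
\end{corollary}

\begin{proof}
Refine the filtration of Theorem \ref{A}(1) so that each $\sigma$ is absolutely irreducible. The graded pieces are unitary, so Lemma \ref{slope} applies to the nonzero ones.
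\end{proof}

Finally, consider a definite unitary group which is $\GL_n(F)$ at a place $v\mid p$. Fix the level away from $v$, and the weight at the other places above $p$. Let $\rho$ be the Galois representation of a classical eigenform. Let $\Pi(\rho)$ be its eigenspace in the cohomology completed at $v$.

\begin{corollary}\label{global}
If $F\neq\Q$ and $\rho_v\otimes\overline{\mathbb Q}_p$ is not a successive extension of characters, then $\Pi(\rho)_{\an}$ has a non-principal subquotient.
\end{corollary}

\begin{proof}
The representation $\Pi(\rho)$ is admissible and unitary. It contains a locally algebraic representation $\pi$ coming from the eigenform. By classical local-global compatibility, the weight of $\pi$ gives the Hodge--Tate weights of $\rho_v$, and the cuspidal support of $\pi$ gives its Frobenius slopes. By Corollary \ref{unitary}, it suffices to show that $\pi$ is not ordinary.

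Suppose that $\pi$ is a constituent of $(\Ind_B^G\delta)^{\an}$ with $\delta$ unitary. A finite dimensional constituent of a Verma module is its head. So $\delta$ is locally algebraic, and $\pi$ is a constituent of the locally algebraic induction of $\delta$.

Unitarity of $\delta$ then says that the Newton and Hodge polygons of $\rho_v$ coincide. Their slopes are distinct. Hence the slope filtration of the filtered module of $\rho_v$ is a full flag of weakly admissible submodules. So $\rho_v$ is a successive extension of characters, a contradiction.
\end{proof}

\section{Computation of Jacquet modules for $\GL_n(\Q)$}

In this section $G=\GL_n(\Q)$ with $n\geq3$, $B$ is the upper triangular subgroup, and $X=B\backslash G$. The bound (\ref{codim}) fails here, and we use unitarity instead.

\subsection{Derived Jacquet modules}

Put $s=\lfloor n/2\rfloor$. Let $P=MN\supset B$ be the parabolic subgroup with $s$ blocks of size $2$, followed by one block of size $1$ if $n$ is odd. Put $N_0=N\cap\GL_n(\Z)$.

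In each block of size $2$, choose a subgroup of $\GL_2(\Z)$ isomorphic to $\Z$ inside the norm one torus of the unramified quadratic extension. Let $A\subset M$ be the product of these subgroups. It acts freely on the flag variety $\mathbf P^1(\Q)^s$ of $M$, with a finite number $\nu$ of orbits. Put $H=NA$; this group is unimodular.

Let $t$ be the central element of $M$ which equals $p^{m_j}$ on the $j$-th block, for integers $m_1>m_2>\cdots$. It normalizes $H$ and contracts $N$.

Let $V$ be an admissible locally analytic representation, or the space of locally analytic vectors of any Banach representation. We regard $H^i(\fh,V)$ as a vector space without topology. Let $\omega$ be a cocycle and $\xi\in\fh$. If $y\mapsto\exp(y\xi)\omega$ is analytic on a disc of radius greater than $1$, then Cartan's formula gives
\begin{equation}\label{cartan}
\exp(\xi)\omega-\omega=d\int_0^1\iota_\xi\big(\exp(y\xi)\omega\big)\,dy,
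\end{equation}
where the integral is taken term by term. This applies to all small $\xi$, so $H$ acts smoothly on $H^i(\fh,V)$. Since $H$ is a union of compact subgroups, taking coinvariants is exact on smooth representations. So
\[
J^i(V)=H^i(\fh,V)_H
\]
is a cohomological $\delta$-functor. It carries the operator $u=[N_0:tN_0t^{-1}]\cdot t$.

Call an $L[u]$-module $E$ \emph{tame} if, for each $a\in L^\times$, it is the direct sum of a finite dimensional module $E_a$ on which $u-a$ is nilpotent and a module on which $u-a$ is bijective. Tame modules are stable under kernels, cokernels and extensions, and $E\mapsto E_a$ is exact. If all $J^i(V)$ are tame, we call $V$ tame and put
\[
\chi_a(V)=\sum_i(-1)^i\dim_LJ^i(V)_a.
\]
If two terms of a short exact sequence are tame, then so is the third, and $\chi_a$ is additive. Replacing $(N,t)$ by $(\bar N,t^{-1})$, where $\bar N$ is opposite to $N$, we define $\bar\chi_a$ in the same way.

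\begin{proposition}\label{emerton}
If $\Pi$ is admissible and unitary and $|a|>1$, then $u-a$ is bijective on $J^i(\Pi_{\an})$ for all $i$.
\end{proposition}

\begin{proof}
We first treat $J^0(\Sigma_{\an})$ for any unitary Banach representation $\Sigma$. Put $G_h=1+p^h\mathrm M_n(\Z)$, with $h$ so large that $N\cap G_h\subset tN_0t^{-1}$. Let $\Sigma_h$ be the Banach space of $G_h$-analytic vectors fixed by $N_0A$. On the union of the $\Sigma_h$ we have the operator $\mathbf u=\sum_{g\in N_0/tN_0t^{-1}}gt$.

Let $v\in\Sigma_h$. Then $tv$ is fixed by $N\cap G_h$. Conjugation by $t^{-1}$ maps the rigid analytic group $M\bar N\cap G_h$ into itself, and $t$ is an isometry of $\Sigma$. Since $G_h=(M\bar N\cap G_h)(N\cap G_h)$, the vector $tv$ is $G_h$-analytic, with analytic norm at most that of $v$. As $N_0$ normalizes $G_h$, the operator $\mathbf u$ has norm at most $1$ on $\Sigma_h$. So $\mathbf u-a$ is bijective on $\bigcup_h\Sigma_h$.

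Now $J^0(\Sigma_{\an})$ is the quotient of $\bigcup_h\Sigma_h$ by its $\mathbf u$-power torsion, and $\mathbf u$ induces $u$. Hence $u-a$ is bijective on it.

Next, $\Sigma$ embeds isometrically in the unitary representation of bounded functions $G\to\Sigma$ which are uniformly continuous for right translation. Iterating on cokernels, we get a resolution $\Pi\to\Sigma^\bullet$ by unitary representations. The restriction of each $\Sigma^j$ to $K=\GL_n(\Z)$ has the form $\mathcal C^0(K,E)$ for a Banach space $E$.

The higher locally analytic vectors vanish for $\Pi$, because it is admissible \cite[\S2.2]{Pan}. They vanish for $\mathcal C^0(K,E)$ by Shapiro's lemma. So $\Pi_{\an}\to\Sigma^\bullet_{\an}$ is a resolution. By the Poincar\'e lemma along the cosets of $K\cap H$, the space $\mathcal C^{\an}(K,E)$ has no higher $\fh$-cohomology. Thus $J^i(\Pi_{\an})$ is the cohomology of the complex $J^0(\Sigma_{\an}^\bullet)$, on which $u-a$ is bijective.
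\end{proof}

\subsection{Principal series}

The $P$-orbits on $X$ are the sets $X_wN$, where $X_w=B\backslash BwM\cong\mathbf P^1(\Q)^s$. Here $w$ runs through the representatives of minimal length of $S_n/S_2^s$. The $N$-orbit of a point of $X_w$ has dimension $\ell(w)$, and its $\bar N$-orbit has dimension $\dim N-\ell(w)$.

\begin{proposition}\label{euler}
Let $V=(\Ind_B^G\delta)^{\an}$, and put $c_w=\delta(wtw^{-1})$. Then $V$ is tame for both $(N,t)$ and $(\bar N,t^{-1})$, and
\[
(-1)^{\dim N}\chi_a(V)=\bar\chi_{a^{-1}}(V)=\nu\sum_{w:\ c_w=a}(-1)^{\ell(w)}.
\]
\end{proposition}

\begin{proof}
Write $V=\Gamma(X,\mathcal L)$, where $\mathcal L$ is the sheaf of locally analytic sections of a line bundle. Let $\mathcal H^i$ be the cohomology sheaves of the complex $\wedge^\bullet\fh^*\otimes\mathcal L$. As $X$ is profinite, $H^i(\fh,V)=\Gamma(X,\mathcal H^i)$.

Each set $X_wN$ is a union of $\nu$ orbits of $H$. Each of these orbits contains a point $x\in X_w$. This point is fixed by $t$, and its stabilizer in $H$ is its stabilizer $N_x$ in $N$. By \cite[\S\S1--2]{BZ}, $H^i(\fh,V)$ has a finite $t$-stable filtration with one graded piece $\text{c-}\Ind_{N_x}^H\mathcal H^i_x$ for each orbit.

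The group $N_x$ acts trivially on the stalk $\mathcal H_x^i$. Indeed, for $\xi\in\fn_x$ the family $\exp(y\xi)$ is algebraic in $y$ and fixes $x$. Given a germ $\omega$, the function $\exp(y\xi)\omega$ is therefore analytic on the product of any disc in $y$ with a small enough neighbourhood of $x$. So (\ref{cartan}) applies.

Integration over $N_x\backslash H$ now identifies the $H$-coinvariants of the graded piece with $\mathcal H^i_x$. The element $t$ scales the measure by $|\det(t\,|\,\fn/\fn_x)|$, and $[N_0:tN_0t^{-1}]=|\det(t\,|\,\fn)|^{-1}$. These determinants are powers of $p$. Hence
\begin{equation}\label{uaction}
u=\det(t\,|\,\fn_x)\cdot t\quad\text{on }\mathcal H^i_x.
\end{equation}

To compute the stalk, choose $t$-stable complements $\fc$ to $\fn_x$ in $\fh$, and $\mathfrak s$ to $\bar\fn_x$ in $\bar\fn$. Then $T_xX=\fc\oplus\mathfrak s$, and the trace form gives $\mathfrak s^*\cong\fn_x$. Let $\mathcal S$ be the germ at $x$ of $x\exp(\mathfrak s)$, and let $R$ be its ring of convergent power series.

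Let $\mathfrak e$ be the Lie algebroid on $\mathcal S$ formed by the $\fh$-valued functions whose vector field is tangent to $\mathcal S$. Projection along $\fc$ identifies $\mathfrak e$ with $R\otimes\fn_x$, compatibly with $t$. So restriction to $\mathfrak e$ is a $t$-equivariant map of complexes
\begin{equation}\label{slice}
\wedge^\bullet\fh^*\otimes\mathcal L_x\longrightarrow\wedge^\bullet\fn_x^*\otimes R\otimes c_w,
\end{equation}
where the last factor is the fibre of the line bundle at $x$.

We claim that (\ref{slice}) is a quasi-isomorphism. The map $(z,\eta)\mapsto z\exp(\eta)$ identifies the germ of $\mathcal S\times\fc$ with that of $X$. If $\gamma\in H$ moves $z\in\mathcal S$ to $z'\in\mathcal S$, then $\exp(-\eta)\gamma\exp(\eta')$ moves $z\exp(\eta)$ to $z'\exp(\eta')$. Differentiating this identifies the action algebroid of $\fh$ with the product of $\mathfrak e$ and the tangent algebroid of $\fc$. It identifies $\mathcal L$ with the pullback of $\mathcal L|_{\mathcal S}$.

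Thus the source of (\ref{slice}) is the de Rham complex in $\eta$ with coefficients in the target. The Poincar\'e lemma for convergent power series proves the claim.

On the target of (\ref{slice}), the operator (\ref{uaction}) is diagonal in a basis of monomials. Its eigenvalues tend to $0$, because $t$ contracts $\mathfrak s^*\cong\fn_x$. So the terms of this complex are tame, and hence so is $V$.

Let $q_1,\dots,q_l$ be the eigenvalues of $t$ on $\fn_x$. Write $[q]$ for the class of a line with eigenvalue $q$. The alternating sum of the eigenvalues of $u$ is
\[
[c_w]\prod_{j=1}^l[q_j]\,\big(1-[q_j]^{-1}\big)\big(1+[q_j]+[q_j]^2+\cdots\big)=(-1)^l[c_w].
\]
Since $l=\dim N-\ell(w)$, this gives the formula for $\chi_a$. For $(\bar N,t^{-1})$ the same computation applies, with $l=\ell(w)$ and with $c_w^{-1}$ in place of $c_w$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Call a character $\delta=\delta_1\otimes\dots\otimes\delta_n$ \emph{resonant} if the numbers $\val(\delta_i(p))$ can be divided into pairs and singletons, each of sum zero. For a finite set $\Delta$ of characters, let $\mathcal C_\Delta$ be the smallest class of admissible locally analytic representations with two properties. It contains $(\Ind_B^G\delta)^{\an}$ for each $\delta\in\Delta$. Whenever it contains two terms of a short exact sequence, it contains the third.

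\begin{theorem}\label{Qp}
Suppose that no character in $\Delta$ is resonant. If $\Pi$ is admissible and unitary and $\Pi_{\an}\in\mathcal C_\Delta$, then $\dim\Pi<\dim X$.
\end{theorem}

\begin{proof}
For $\delta\in\Delta$ and $w\in S_n$, the valuation of $\delta(wtw^{-1})$ is a linear form in the $m_j$. It is nonzero because $\delta$ is not resonant. Choose $m_1>m_2>\cdots$ so that none of these finitely many forms vanishes.

Fix $K=K(\fl)$, and let $\kappa$ be the number of $K$-orbits on $X$. Compute $e_r$ in dimension $m=\dim X$, at a fixed radius close to $1$. Lemma \ref{compare}, applied to the continuous induction, gives $e_r((\Ind_B^G\delta)^{\an})=\kappa$ for $\delta\in\Delta$. We also have
\[
\sum_w(-1)^{\ell(w)}=\lim_{q\to-1}\frac{\prod_{j=1}^n(1+q+\dots+q^{j-1})}{(1+q)^s}=s!.
\]
By Proposition \ref{euler} and additivity, every $V\in\mathcal C_\Delta$ is tame and satisfies:
\begin{enumerate}
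\item[(i)] $\chi_a(V)=0$ if $|a|=1$;
\item[(ii)] $\chi_a(V)=(-1)^{\dim N}\bar\chi_{a^{-1}}(V)$;
\item[(iii)] $\kappa\sum_a\chi_a(V)=(-1)^{\dim N}\nu\,s!\,e_r(V)$, the sum being finite.
\end{enumerate}

Take $V=\Pi_{\an}$. Proposition \ref{emerton} gives $\chi_a(V)=0$ for $|a|>1$. The same proposition for $(\bar N,t^{-1})$, together with (ii), gives $\chi_a(V)=0$ for $|a|<1$. By (i) and (iii), $e_r(V)=0$. Hence $\dim\Pi<\dim X$ by Lemma \ref{compare}.
\end{proof}

\begin{corollary}\label{crys}
Theorem \ref{C} is true.
\end{corollary}

\begin{proof}
Let $\Delta$ be the set of characters inducing the $\mathrm{PS}(v,w)$. We have $\mathrm{PS}(v,w)=\mathcal F_B^G(M(\mu_v),\psi_w)$. Here the $\psi_w$ are smooth characters, and the highest weights $\mu_v$ of the Verma modules form one orbit for the dot action.

Since $\phi_i\phi_j^{-1}\neq|x|$, the smooth induction of $\psi_w$ to any standard Levi subgroup is irreducible. By \cite{OS}, the constituents of the $\mathrm{PS}(v,w)$ are therefore the representations $\mathcal F_B^G(L(\mu_v),\psi_w)$, where $L(\mu_v)$ is the simple quotient of $M(\mu_v)$.

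These representations are elementary over $X$. They lie in $\mathcal C_\Delta$, by exactness of $\mathcal F_B^G$ and induction on $\mu_v$. Hence $\Pi_{\an}\in\mathcal C_\Delta$. One of its constituents has the same dimension as $\Pi$, so $\dim\Pi=\dim X$ by Proposition \ref{growth}. By Theorem \ref{Qp}, some character in $\Delta$ is resonant. As $x|x|$ is unitary, this is the assertion.
\end{proof}

\end{document}
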